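\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath, amsthm, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Persistence of rational curves]{On the persistence of rational curves on Calabi-Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a family of Calabi-Yau threefolds whose special fibre, singular or not, contains a ruled surface that crosses itself at three or more points of a general ruling. We show that rational curves are Zariski dense in the very general fibre, unless the rulings deform or their base carries a one-form which the crossings preserve up to constants. No assumption is made on the Picard number.
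\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a Calabi-Yau threefold, by which we mean a smooth complex projective threefold with trivial canonical bundle and finite fundamental group.

The general results on rational curves in $X$ come from the boundary of the nef cone. This approach began with Wilson \cite{Wil89}, and gives a rational curve when $b_2(X)>13$ \cite{HW92}. After the work of Peternell \cite{Pet91}, Oguiso \cite{Ogu93} conjectured that a single non-zero nef non-ample divisor is enough. Diverio and Ferretti \cite{DF14} proved this for $b_2(X)>4$; see also \cite{LOP}. The semiampleness theorem announced in \cite{OAIa} covers the remaining cases. None of this applies when $b_2(X)=1$, and none of it produces many curves. The expected answer is the following.

\begin{conjecture}[cf. \cite{Lan86}]\label{conj}
Every Calabi-Yau threefold contains a rational curve, and the union of its rational curves is Zariski dense.
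\end{conjecture}

In Picard number one, it is natural to look for curves on a special or singular member of the family of $X$, and then to deform them. Clemens did so for the quintic \cite{Cle83}; see also \cite{Zah18}. An isolated rational curve in the smooth locus always deforms. A curve which moves in a ruled surface need not, as Wilson found for elliptic ruled surfaces \cite{Wil92}. The obstruction is a one-form on the base of the ruling, and only the rulings over its zeros survive; compare \cite{AK91}. The form may have no zeros, or have them only at degenerate rulings which one cannot control. At best, it leaves finitely many curves.

We show that when the ruled surface crosses itself, the obstruction is instead a source of infinitely many rational curves. A \emph{net} is a family of rulings, parametrized by a curve $M$, whose swept surface crosses itself transversally at three or more points of a general ruling. A one-form on $M$ is \emph{parallel} if passing from one ruling to another through crossings changes it only by a constant factor. Precise definitions are given below.

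\begin{theorem}\label{main}
Let $\cX\to B$ be a degeneration of Calabi-Yau threefolds whose special fibre $X_0$ carries a net with base $M$. Then at least one of the following holds:
\begin{itemize}
\item[(i)] all the rulings deform to the nearby fibres,
\item[(ii)] $M$ carries a non-zero regular parallel one-form,
\item[(iii)] rational curves are Zariski dense in the very general fibre.
\end{itemize}
If some fibre contains no rational curve, then {\rm (ii)} holds with a form which, on each component of $M$, vanishes either identically or nowhere.
\end{theorem}

The fibre $X_0$ may be smooth, or arbitrarily singular away from the rulings. It may for instance be the nodal threefold in a conifold transition. Nothing is required of the degenerate rulings, nor of the order at which the obstruction first appears. The last assertion of the theorem gives an existence criterion which can be checked at finitely many points.

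\begin{corollary}\label{exist}
Suppose that $X_0$ carries a net with connected base, and that at one crossing exactly one of the two rulings is tangent to the other sheet. Then every fibre of $\cX\to B$ contains a rational curve.
\end{corollary}

For smooth threefolds we obtain a criterion for density.

\begin{corollary}\label{dense}
Let $X$ be a Calabi-Yau threefold containing smooth surfaces $D_1,D_2$, fibred in rational curves over smooth projective curves $\overline M_1,\overline M_2$, with $g(\overline M_1)\ge2$. Suppose that they meet transversally along an irreducible curve $\Lambda$ of degree at least three over both bases, and that $\C(\overline M_1)\cap\C(\overline M_2)=\C$ inside $\C(\Lambda)$. Then rational curves are Zariski dense in the very general deformation of $X$.
\end{corollary}

These results fall short of Conjecture \ref{conj}. We do not know that a given family has a member carrying a net, and our method says nothing about a threefold with no deformations.

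\bigskip

The proof glues rulings into trees and smooths the nodes, as in \cite{GHS03}. The obstruction of a tree is the sum of those of its components, and we make this sum vanish by reducing modulo a prime. Reduction modulo $p$ is also used to construct rational curves on $K3$ surfaces \cite{BHT11,LL12,CGL22}, where it produces new divisor classes. Here it produces periodic sequences of rulings whose return map is close to the identity. We borrow this use of Hrushovski's theorem \cite{Hru04} from Amerik \cite{Ame11}.

\subsection{Notation and conventions}

A \emph{degeneration} is a flat projective morphism $\cX\to B$ onto a smooth connected complex algebraic curve with a marked point $0$. We require the fibres over $B\setminus\{0\}$ to be smooth connected threefolds, and we fix a nowhere vanishing relative three-form $\Omega$ on the smooth locus of the morphism. The fundamental group plays no role in Theorem \ref{main}. We write $s$ for a local parameter at $0$, $U$ for the smooth locus of $X_0$, and $\cK\to B$ for the space of stable maps of genus zero to the fibres. In each degree, $\cK$ is proper over $B$.

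A \emph{ruling} is an immersion $\P^1\to U$, birational onto its image, which has normal bundle $\cO\oplus\cO(-2)$ and moves in a one-parameter family. The general fibre of a ruled surface immersed birationally in $U$ is an example. The space of rulings is smooth of dimension one. Let $M$ be a non-empty open subset of finite type, with universal family $q\colon\cC\to M$. The evaluation map $e\colon\cC\to U$ is then an immersion.

A \emph{net} consists of such an $M$, a smooth locally closed curve $\Gamma\subset\cC$ quasi-finite over $M$, and an involution $\iota$ of $\Gamma$, subject to three conditions:
\begin{itemize}
\item[(a)] for $c\in\Gamma$ we have $e(\iota c)=e(c)$, and the sheets of $e$ at $c$ and $\iota c$ are transverse,
\item[(b)] $\Gamma$ has degree at least three over each component of $M$,
\item[(c)] the graph whose vertices are the components of $M$, with an edge joining the components of $q(c)$ and $q(\iota c)$ for each $c$, is connected.
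\end{itemize}
The map $q|_\Gamma$ is ramified at $c$ exactly when the ruling through $c$ is tangent to the sheet at $\iota c$.

A \emph{chain} is a sequence $c_1,\dots,c_\ell$ in $\Gamma$ with $q(c_{j+1})=q(\iota c_j)$ and $c_{j+1}\ne\iota c_j$. Its ends are $a=q(c_1)$ and $b=q(\iota c_\ell)$. A one-form $\theta$ on $M$ is \emph{parallel} if $a^*\theta$ and $b^*\theta$ are linearly dependent over $\C$ on every irreducible curve of chains. This property, like (a)--(c), is unaffected if we remove a finite $\iota$-stable set from $\Gamma$.

\section{Trees of rulings and rational curves}

Let $f\colon C\to U$ be an unramified stable map of genus zero. Locally $f$ is a regular embedding, so it has a normal bundle $N_f$ of rank two. Its deformations have tangent space $H^0(N_f)$ and obstructions in $H^1(N_f)$. The form $\Omega$ identifies $\det N_f$ with $\omega_C$, so these two spaces are dual to each other.

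When they have dimension one, a local chart of $\cK$ at $f$ is given by a single equation
\[
h(s,t)=0
\]
in a bidisc. The obstruction to a small extension is the value of $h$, multiplied by a fixed generator of $H^1(N_f)$.

This applies to a ruling, and then $s$ divides $h$. The order to which it does so is constant on each component of $M$. Let $v$ be the least of these orders. If $v=\infty$, we are in case (i) of Theorem \ref{main}. \emph{From now on we assume that $v$ is finite.}

The restriction of $\cK$ to $\C[s]/(s^v)$ is, along $M$, a smooth relative curve $M_v$, with universal family $\cC_v$. Consider the obstruction to extending this family over local flat liftings of $M_v$ to $\C[s]/(s^{v+1})$. It is a section of $R^1q_*N\simeq\Omega^1_M$, where $N$ is the normal bundle of the rulings. We call it the \emph{obstruction form} and denote it by $\theta$. Locally it is the coefficient of $s^v$ in $h$, up to a unit. Thus $\theta$ is regular and non-zero, although it may vanish on some components.

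\bigskip

For the rest of this section, we remove from $\Gamma$ the ramification points of $q|_\Gamma$ and their images under $\iota$. Let $T$ be a finite tree. A point of $M_T$ assigns a ruling to each vertex of $T$, and a point of $\Gamma$ on that ruling to each half-edge at the vertex. We require that the two halves of an edge be exchanged by $\iota$, and that distinct half-edges at a vertex give distinct points. Then $M_T$ is a smooth curve, and the projection $p_i\colon M_T\to M$ given by a vertex $i$ is \'etale. Set
\[
\Theta_T=\sum_{i\in T}p_i^*\theta.
\]
We say that $x\in M_T$ is \emph{balanced} if it is an isolated zero of $\Theta_T$.

Gluing the rulings of $x$ along the edges gives a stable map $f_x\colon C=\bigcup C_i\to U$ of genus zero. At each node, neither branch is tangent to the sheet of the other. In particular $f_x$ is unramified.

\begin{proposition}\label{lift}
For every $x\in M_T$ we have $H^0(N_{f_x})=T_xM_T$. The local equation $h$ of $\cK$ at $f_x$ is divisible by $s^v$, and the obstruction at order $v$ is $\Theta_T(x)$. If $x$ is balanced, then $f_x$ lies on a component of $\cK$ which dominates $B$.
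\end{proposition}

\begin{proof}
Let $N_i$ be the normal bundle of the ruling $C_i$. A section $\sigma$ of $N_{f_x}$ restricts to a section $\sigma_i$ of $N_i$ with at most simple poles at the nodes, each in the direction of the other branch. There is a pole at a node exactly when $\sigma$ smooths that node to first order \cite[Section 2]{GHS03}.

The subbundle $\cO\subset N_i$ is tangent to the sheet, so a pole of $\sigma_i$ remains a pole in the quotient $N_i/\cO\simeq\cO(-2)$. But $\cO(-2)$ has no section with a single simple pole. Hence $\sigma$ does not smooth the node on a leaf of $T$. Removing leaves one at a time, we see that it smooths no node, so $\sigma_i\in H^0(N_i)$ for all $i$.

Suppose that $\sigma_i=0$ and that $j$ is adjacent to $i$. The value of $\sigma_j$ at their common node then points along $C_i$. It is also tangent to the sheet of $C_j$, so it is zero, and $\sigma_j=0$. Thus $h^0(N_{f_x})\le1$, and the first assertion follows.

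By transversality, $\cC_v\times_{\cX}\cC_v$ is smooth of relative dimension one over $\C[s]/(s^v)$ at the points $(c,\iota c)$, and its projections to $M_v$ are \'etale there. So $M_T$ extends to a smooth relative curve $M_{T,v}$, carrying a family of glued maps. By the first assertion, $M_{T,v}$ is mapped isomorphically near $x$ onto the subscheme $s^v=0$ of the bidisc. Therefore $s^v$ divides $h$. Moreover, every deformation of $f_x$ is a tree of deformed rulings modulo $s^v$.

To compute the obstruction, take such a tree over $\C[s]/(s^v)$ and extend it locally to the next order. Near each node, extend the two branches so that they still meet. On the complement of the nodes, choose any local extensions. On each $C_i$, the differences of these extensions form a \v Cech cocycle for $\theta(p_i(x))$. Pairing with $\sigma\in T_xM_T$ is a sum of residues, to which $C_i$ contributes $\theta(dp_i(\sigma))$. The total is $\Theta_T(\sigma)$.

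This holds at all points near $x$, so the restriction of $h/s^v$ to $s=0$ has the same zeros as $\Theta_T$. If $x$ is balanced, the curve $h/s^v=0$ therefore passes through the origin and has no branch in $s=0$.
\end{proof}

A family of stable maps over the normalization of such a branch will be called a \emph{lift} of $x$. Since $\cK$ is proper, a single lift gives a rational curve in every fibre.

For density, we must also tell when a lift leaves a given divisor. Consider a half-edge at a vertex $i$, with corresponding point $c\in\Gamma$. Cut the edge, and let $T'$ be the part of $T$ which contains $i$. The projection $M_T\to\Gamma$ given by the half-edge is \'etale, so we may regard
\[
\sum_{j\in T'}(p_j^*\theta)(x)
\]
as an element of $T^*_c\Gamma$. We call it the \emph{tension} of $x$ at that half-edge.

\begin{lemma}\label{tension}
Let $F$ be a non-zero section of a line bundle on a Zariski neighbourhood of $X_0$. There is a nowhere dense Zariski closed subset $V\subset T^*\Gamma$ with the following property: if $F$ vanishes on a lift of $x$, then all the tensions of $x$ lie in $V$.
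\end{lemma}

\begin{proof}
We may put finitely many fibres of $T^*\Gamma$ into $V$, so it is enough to work over a dense open subset of each component of $\Gamma$. On an \'etale neighbourhood, choose algebraic coordinates $(s,t,y,z)$ such that the sheets of $\cC_v$ at $c$ and $\iota c$ are $y=s^v=0$ and $z=s^v=0$ respectively. Then $t$ is a coordinate on $\Gamma$. Since $yz$ vanishes on the lift modulo $s^v$, we have
\[
yz=s^vu
\]
for a holomorphic function $u$ on the total space of the lift near the node. Let $(t_0,u_0)$ be the value of $(t,u)$ at the node.

First we relate $u_0$ to the tension. Write $\Omega=g\,dt\wedge dy\wedge dz$, and let $(R,\mathfrak m)$ be the local ring of the base of the lift. By Proposition \ref{lift} applied to $T'$, the tension is the obstruction to extending the subtree $T'$ from $R/(s^v)$ to $R/s^v\mathfrak m$. Away from $c$, the lift provides such an extension. Near $c$, choose one inside $y=0$. The difference of the two is a normal vector field on a punctured disc, with $y$-component $u/z$. Pair it with a tangent vector $\sigma$ to $M_{T'}$, represented near $c$ by a field tangent to the sheet, and tangent to $\Gamma$ at $c$. The residue is $\pm g(c)\,u_0\,dt(\sigma)$. So the tension is $\pm g(c)\,u_0\,dt$.

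Next, expand $F=\sum F_{\alpha\beta\gamma}(t)\,y^\alpha z^\beta s^\gamma$; the coefficients are algebraic functions of $t$. Let $m$ be the least value of $v\alpha+\gamma$ over the non-zero terms, and $l$ the least value of $\beta-\alpha$ among the terms which attain $m$. Put
\[
P(t,u)=\sum_{v\alpha+\gamma=m,\ \beta-\alpha=l}F_{\alpha\beta\gamma}(t)\,u^\alpha.
\]
This polynomial in $u$ is non-zero, because $\alpha$ determines $\beta$ and $\gamma$. It does not depend on the lift.

On the lift, where $z\ne0$, substitute $y=s^vu/z$ in the equation $F=0$ and divide by $s^mz^l$. Then restrict to the branch $C_i$ and let $z$ tend to zero. We get $P(t_0,u_0)=0$. Together with the formula for the tension, this equation defines $V$.
\end{proof}

\section{Arithmetic of the obstruction form}

In this section we construct balanced trees, and deduce the following precise form of our main result.

\begin{theorem}\label{precise}
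If the obstruction form of a net is not parallel, then rational curves are Zariski dense in the very general fibre.
\end{theorem}

The idea is as follows. Suppose that two rulings of a tree contribute forms with non-constant ratio. A suitable linear combination of these forms has an isolated zero. To realize the combination by a tree, we need many copies of the same configuration, but two copies cannot be attached at the same point. Over $\overline{\F}_p$ we find a closed chain of rulings and run around it many times, attaching one copy at each turn. A power of the return map is the identity to any prescribed order, so all the copies contribute the same jet. The contribution of the closed chain itself disappears after $p$ turns.

Closed chains will come from the following theorem of Hrushovski \cite{Hru04}, in the form proved by Varshavsky.

\begin{theorem}[\cite{Var18}]\label{frob}
Let $Y$ and $Z$ be irreducible varieties over $\overline{\F}_p$, with $Y$ defined over a finite field, and let $\mathrm{Fr}$ be the corresponding Frobenius endomorphism of $Y$. If $f_1,f_2\colon Z\to Y$ are dominant, then the points $z$ such that $f_2(z)=\mathrm{Fr}^j(f_1(z))$ for some $j\ge1$ are Zariski dense in $Z$.
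\end{theorem}

The statement we need no longer involves the threefold.

\begin{proposition}\label{balanced}
Suppose that $q|_\Gamma$ is \'etale and that $\theta$ is not parallel. For every nowhere dense Zariski closed $V\subset T^*\Gamma$, there are a tree $T$ and a balanced point of $M_T$ having a tension outside $V$.
\end{proposition}

We begin with some preparations. After shrinking $\Gamma$, we may assume that $V\to\Gamma$ has finite fibres. Choose an irreducible open set $Z$ of the curve of chains of some length $\ell$, on which $a^*\theta$ and $b^*\theta$ are linearly independent. After shrinking $Z$, both forms vanish nowhere on it, and
\[
r=b^*\theta/a^*\theta\colon Z\longrightarrow\mathbb A^1
\]
is \'etale.

Spread out $M,\Gamma,\iota,\theta,V,Z$ and their irreducible components over a finitely generated ring $A\subset\C$. After localizing $A$, the curves $M,\Gamma,Z$ are smooth over $A$, their components have geometrically irreducible fibres, and $\iota$ has no fixed points. We may also assume that (b), (c) and the properties just listed hold in every fibre. By constructibility, there is an integer $n$ such that in every geometric fibre:
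\begin{itemize}
\item at most $n$ points of $M$ have fewer than three preimages in $\Gamma$,
\item the fibres of $q|_\Gamma$, of $a\colon Z\to M$ and of $V\to\Gamma$ have at most $n$ points,
\item $r$ omits at most $n$ values.
\end{itemize}
Fix a homomorphism $A\to k=\overline{\F}_p$ with $p>3n^2+n$.

Let $G$ be the graph whose vertices are the points of $M(k)$, whose half-edges are the points of $\Gamma(k)$, and whose edges are the orbits of $\iota$. Chains are the paths without backtracking in $G$. Let $\widetilde G$ be the universal cover of a connected component.

Each edge identifies the completed local rings of $M$ at its two ends. Since $\widetilde G$ is a tree, the rings at all its vertices are thereby identified with a single ring $k[[t]]$. So each vertex $w$ of $\widetilde G$ carries a form $\theta_w\in k[[t]]\,dt$. A finite subtree $T\subset\widetilde G$ defines a point of $M_T(k)$, at which the germ of $\Theta_T$ is $\sum_{w\in T}\theta_w$.

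A deck transformation $g\ne1$ translates a line of $\widetilde G$, called its axis. It induces an automorphism $\phi_g$ of $k[[t]]$, and $\theta_{gw}=\phi_g(\theta_w)$.

\begin{lemma}\label{weights}
Let $g\ne1$ be a deck transformation, and suppose that $\theta_w(0)\ne0$ for some vertex $w$ off its axis. Let $\eta$ be an $\F_p$-linear combination of forms $\theta_w$ at vertices off the axis, with $\eta\ne0$ and $\eta(0)=0$. Then some finite subtree of $\widetilde G$ is balanced and has a tension outside $V$.
\end{lemma}

\begin{proof}
Choose $N$ such that $\eta\not\equiv0$ modulo $t^N$. All congruences below are modulo $t^N$. The truncation of $\phi_g$ modulo $t^{N+1}$ is defined over a finite field, so it has finite order. Replacing $g$ by a power, we get $\theta_{gw}\equiv\theta_w$ for all $w$. We then replace $g$ by $g^p$. If $I$ is a set of consecutive vertices forming a fundamental domain for $g$ on the axis, we now have $\sum_{w\in I}\theta_w\equiv0$.

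For $w$ off the axis, let $P_w$ be the path from the axis to $w$, with its foot on the axis omitted. Let $\sigma_w$ be the sum of the forms at the vertices of $P_w$. Then $\theta_w$ is either $\sigma_w$ or $\sigma_w-\sigma_{w'}$, where $w'$ precedes $w$. Hence there is a vertex $w_0$ with $\sigma_{w_0}(0)\ne0$. Since we are in characteristic $p$, we can also write
\[
\eta=\sigma_{w_1}+\dots+\sigma_{w_J},\qquad J>p,\quad w_1=\dots=w_p=w_0.
\]
Translating the $w_j$ by powers of $g$ turns this equality into a congruence, and allows us to assume that all the feet lie in $I$.

Let $T$ be the subtree with vertex set $\bigcup_{j=1}^J g^j(I\cup P_{w_j})$. The union is disjoint, so $\Theta_T\equiv\eta$, and $T$ is balanced.

For $1\le j\le p$, consider the half-edge leading from $g^jI$ to $g^{j+1}I$. All these half-edges lie over the same point of $\Gamma$. As $\phi_g$ is tangent to the identity, their tensions are $j\,\sigma_{w_0}(0)$. These are $p>n$ distinct covectors, so one of them is not in $V$.
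\end{proof}

\begin{proof}[Proof of Proposition \ref{balanced}]
We first show that Lemma \ref{weights} applies to some component of $G$. There are two cases.

\smallskip
\emph{First case: in some component, there is $g\ne1$ with $\phi_g=\mathrm{id}$.} One period of the axis is then a chain at which the two end maps agree formally. So they agree on a whole component of the curve of chains. It follows that, on some component of $M$, all but finitely many points lie on a closed chain of one fixed length.

An infinite component of $G$ contains infinitely many points of some component of $M$, and hence, by (c), of every component. Since valences are bounded, it contains infinitely many disjoint cycles.

In a finite component with first Betti number at most one, the sum of the numbers $\operatorname{val}(w)-2$ is at most zero. A vertex of valence at least three contributes at least $1$, and any other vertex at least $-2$. So all these components together have at most $3n$ vertices. Every other vertex lies in a component whose fundamental group is free of rank at least two.

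At least $p-n>3n^2$ chains $z\in Z(k)$ satisfy $r(z)\in\F_p$. Hence one of them lies in a component of the latter kind. Lift it to $\widetilde G$, call its ends $w_1,w_2$, and put
\[
\eta=\theta_{w_2}-r(z)\,\theta_{w_1}.
\]
We have $\theta_{w_1}(0)\ne0$, and $\eta$ has a simple zero because $r$ is \'etale. Let $g_1,g_2$ be two members of a free basis of the deck group. Their axes have no end in common, so for large $j$ the axis of $g_2^jg_1g_2^{-j}$ avoids $w_1$ and $w_2$. Thus the lemma applies.

\smallskip
\emph{Second case: $\phi_g\ne\mathrm{id}$ whenever $g\ne1$.} By (b) there are chains of every length, so there is a chain $c_1,\dots,c_j$ with $j>1$ whose first and last entries lie on the same component of $\Gamma$. Apply Theorem \ref{frob} to the component of the curve of chains through it, and to the two \'etale maps given by $c_1$ and $c_j$. We use a finite field over which all the data are defined. We obtain infinitely many chains in which $c_j$ is a Frobenius conjugate of $c_1$. Concatenating the successive conjugates of such a chain gives a periodic path without backtracking. So infinitely many vertices of $G$ lie on such paths.

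Call a vertex \emph{special} if it has valence less than three, or if it is missed by a component of $\Gamma$ dominating its component of $M$, or if it lies in $\overline{a(Z)}\setminus a(Z)$. There are finitely many special vertices. Let $m$ be the number of components of $M$. Choose a vertex on a periodic path at distance more than $\ell+2m+1$ from all special vertices. The path lifts to the axis of a deck transformation $g$.

Leave the axis at this vertex by a third edge, and go $\ell+m+1$ steps without backtracking. By (c), at most $m$ further steps lead to a vertex $w_1$ over $a(Z)$. From there, follow a chain of $Z$ to its other end $w_2$. Both $w_1$ and $w_2$ are off the axis, and $\theta_{w_1}(0)\ne0$.

Replace $g$ by a power, so that $\phi_g$ is tangent to the identity. The two forms
\[
\eta_i=\theta_{gw_i}-\theta_{w_i},\qquad i=1,2,
\]
then vanish at $0$. If both were zero, $\phi_g$ would fix $r=\theta_{w_2}/\theta_{w_1}$. But $r-r(0)$ is a local parameter, so $\phi_g$ would be the identity. Hence one $\eta_i$ is non-zero, and the lemma applies again.

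\smallskip
In both cases we have found a tree $T$ and a balanced point of $M_T(k)$ with a tension outside $V$. The scheme $M_T$ is a smooth relative curve over $A$. Near our point, the zero scheme of $\Theta_T$ is cut out by one equation, which does not vanish identically on the fibre. So it is flat and quasi-finite over $A$ there, and every neighbourhood of the point in it meets the generic fibre. Having a given tension outside $V$ is an open condition. We therefore obtain a complex point with the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{precise}]
Let $L$ be relatively ample. By Lemma \ref{tension} and Proposition \ref{balanced}, no non-zero section of $L^d$ on the generic fibre vanishes on all the lifts of balanced trees. For fixed $d$ the space of sections has finite dimension, so finitely many lifts already have this property. The corresponding rational curves then have it in all but finitely many fibres. It remains to let $d$ vary.
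\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If $v=\infty$, then (i) holds, and every fibre contains a rational curve. Otherwise, either $\theta$ is parallel and (ii) holds, or Theorem \ref{precise} gives (iii).

Suppose that some fibre has no rational curve. Then $v$ is finite, and there is no balanced tree by Proposition \ref{lift}. So $\theta$ is parallel by Proposition \ref{balanced}. The tree with one vertex shows that $\theta$ has no isolated zero.
\end{proof}

Corollary \ref{exist} is the case $\ell=1$ of the next statement, which also applies to unions of smooth ruled surfaces.

\begin{corollary}\label{chains}
Suppose that $X_0$ carries a net. Assume that each component of $M$ contains both ends of some chain $c_1,\dots,c_\ell$ such that $q|_\Gamma$ is ramified at $c_1$, and at none of $\iota c_1,c_2,\iota c_2,\dots,\iota c_\ell$. Then every fibre contains a rational curve.
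\end{corollary}

\begin{proof}
If not, there is a parallel form $\theta$ which vanishes nowhere on some component of $M$. Take the chain given for that component. Near it, the curve of chains is smooth, $a$ is ramified and $b$ is \'etale. So $a^*\theta$ has an isolated zero at a point where $b^*\theta$ does not vanish. The two forms are therefore linearly independent, a contradiction.
\end{proof}

\begin{remark}
Parallel forms can prevent every tree from lifting. Let $X_0=S\times E$, where $E$ is an elliptic curve and $S$ is a $K3$ surface containing a nodal rational curve $C$ with at least two nodes. The translates of $C$ form a net with base $E$, on which the invariant form is parallel. Deform $S$ projectively in such a way that the class of $C$ does not remain algebraic. Then no tree deforms, since the class of a tree is a multiple of that of $C$.
\end{remark}

\section{On a conjecture of Lang}

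One motivation of \cite{DF14} was Kobayashi's conjecture, which predicts an entire curve in every Calabi-Yau threefold. A proof has been announced in \cite{OAIb}. Lang's conjectures \cite{Lan86} ask for algebraic curves as well. They predict that the non-constant images of $\P^1$ and of abelian varieties are Zariski dense in any variety which is not of general type. Corollary \ref{dense} confirms this for the very general deformation of the threefolds to which it applies.

\begin{proof}[Proof of Corollary \ref{dense}]
The smooth fibres of $q_i\colon D_i\to\overline M_i$ form a net with base $M_1\sqcup M_2$, in which $\Gamma$ consists of two copies of an open subset of $\Lambda$. The deformations of $X$ are unobstructed by the Bogomolov-Tian-Todorov theorem, and projective because $H^2(X,\cO_X)=0$. So there is a projective family over a smooth connected variety $W$ which is versal at the point corresponding to $X$.

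For $\xi\in H^1(X,T_X)$, the first order obstruction to deforming a ruling is the image of $\xi$ in $H^1(N)$. As a form on $\overline M_1$, it equals, up to a constant factor,
\[
\theta_\xi=q_{1*}\bigl((\xi\,\lrcorner\,\Omega)|_{D_1}\bigr).
\]
Every holomorphic one-form $\alpha$ on $\overline M_1$ arises in this way. Indeed, let $j$ be the inclusion of $D_1$. The class $j_*q_1^*\alpha\in H^{2,1}(X)$ restricts to $c_1(K_{D_1})\cdot q_1^*\alpha$, whose integral along the fibres is $-2\alpha$.

Consider the chains of length two which go from $M_1$ through $M_2$ back to $M_1$. The forms $\alpha$ such that $a^*\alpha$ and $b^*\alpha$ are linearly dependent on every irreducible curve of such chains make up a Zariski closed set. Suppose that it is the whole space. On each such curve, the injective linear maps $a^*$ and $b^*$ are then proportional. Since $g(\overline M_1)\ge2$, we may choose independent forms $\alpha,\alpha'$, and their ratio satisfies
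\[
a^*(\alpha/\alpha')=b^*(\alpha/\alpha').
\]
This non-constant function of $\C(\overline M_1)$ is thus constant on the general fibre of $\Lambda\to\overline M_2$. So it belongs to $\C(\overline M_2)$, contrary to the hypothesis.

It follows that, along any curve in $W$ through $X$ with general tangent direction, we have $v=1$ and the obstruction form is not parallel. Suppose that the rational curves of the geometric generic fibre over $W$ lay in a divisor. The same divisor would contain all the rational curves in the fibres outside a countable union of proper subvarieties of $W$. A very general curve through $X$ would then contradict Theorem \ref{precise}. Density in the very general fibre follows as in the proof of that theorem.
\end{proof}

Finally, suppose that $X$ is a Calabi-Yau threefold without rational curves. By our results, any net on a deformation or degeneration of $X$ has the following properties:
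\begin{itemize}
\item[(i)] its base carries a parallel one-form which vanishes nowhere on at least one component;
\item[(ii)] if its base is connected, the two projections of the double curve to the base have the same ramification index at every point.
\end{itemize}

One would like to deduce that every Calabi-Yau threefold admitting a conifold transition contains a rational curve. For this one would have to handle parallel forms, surfaces with too few transverse crossings, and families whose general member passes through a node or is not a ruling in our sense. We have not been able to do so.

\end{document}
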